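\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Density problem}

\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ima}{\operatorname{Im}}

\title[The triangle bound in the hyperbolic plane]
{The triangle bound in the hyperbolic plane holds for packings and fails for coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We decide whether Fejes T\'oth's triangle bounds for congruent disks in the hyperbolic plane apply to density measured in large disks. The packing bound does, for every radius. The covering bound does not: each regular covering is beaten by a covering whose density exists uniformly about all centers, and large disks can cover with density below $\sqrt{12}/\pi$.
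\end{abstract}
\maketitle

\section{Introduction}

Let $\HH$ be the hyperbolic plane of curvature $-1$, and let $B(o,R)$ be the closed disk with center $o$ and radius $R$. For a locally finite family $\cC$ of congruent disks, put
\[
\Theta_{\cC}(o,R)=\frac1{\area B(o,R)}\sum_{D\in\cC}\area\bigl(D\cap B(o,R)\bigr).
\]
The limit as $R\to\infty$, when it exists, is the \emph{density} of $\cC$ about $o$. We call it a \emph{uniform density} if it is independent of $o$ and the convergence is uniform in $o$. The uniform density of a point set $Z$ is defined in the same way from $\#(Z\cap B(o,R))/\area B(o,R)$.

In the Euclidean plane the triangular lattice gives the densest packing, by Thue's theorem, and the thinnest covering, by Kershner's theorem~\cite{Kershner}. In 1953 L.~Fejes T\'oth~\cite{FT1,FT2} found the corresponding hyperbolic constants; see also~\cite{FT3}. For real $N>6$, let $T_N$ be the equilateral triangle with angles $2\pi/N$. Its side $2\rho_N$ and circumradius $r_N$ satisfy
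\[
\cosh\rho_N=\frac1{2\sin(\pi/N)},\qquad
\cosh r_N=\frac{\cot(\pi/N)}{\sqrt3},
\]
and each of $\rho_N,r_N$ takes every positive value once. With $n_N=3/(\pi(N-6))$, the \emph{triangle bounds} are
\[
d_N=n_N\area B(o,\rho_N)=\frac{3\csc(\pi/N)-6}{N-6},\qquad
\vartheta_N=n_N\area B(o,r_N)=\frac{\sqrt{12}\cot(\pi/N)-6}{N-6}.
\]
As $N\to\infty$, the first increases to $3/\pi$ and the second decreases to $\vartheta_\infty=\sqrt{12}/\pi$. For integer $N$, copies of $T_N$ tile $\HH$. The disks of radius $\rho_N$ and $r_N$ about the vertices then form the \emph{regular} packing and covering, of densities $d_N$ and $\vartheta_N$.

Fejes T\'oth proved his bounds cell by cell. In the Euclidean plane such a result passes at once to the density. In $\HH$ a fixed proportion of every large disk lies near its boundary, and this passage breaks down. B\"or\"oczky~\cite{Bo1} even found a packing to which two tilings by congruent cells assign different densities. Accounts of this difficulty are given in~\cite{FK,BR2}. It leaves the following question, which to our knowledge has remained open.

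\begin{problem}
Suppose that $\cC$ has a density. Must it be at most $d_N$ if $\cC$ is a packing by disks of radius $\rho_N$? Must it be at least $\vartheta_N$ if $\cC$ is a covering by disks of radius $r_N$?
\end{problem}

Both answers are affirmative for arrangements with a cocompact symmetry group. Bowen and Radin~\cite{BR1,BR2} treated random packings with an isometry-invariant law, for which the density exists almost surely and obeys the bound. Table~\ref{tab} compares these results with ours.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|c|l|}
\hline
Notion of density & Packing bound & Covering bound & Reference\\
\hline
In each cell of a triangulation & holds & holds & Fejes T\'oth~\cite{FT1,FT2}\\
In each Voronoi cell & holds & & B\"or\"oczky~\cite{Bo2}\\
In large disks, invariant random case & holds & & Bowen--Radin~\cite{BR1,BR2}\\
In large disks, general case & holds & fails & This paper\\
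\hline
\end{tabular}
\smallskip
\caption{The triangle bounds under different notions of density.}
\label{tab}
\end{table}

We answer both parts of the problem. For coverings the answer is negative, even when the density is uniform.

\begin{thm}\label{thm:cover}
\begin{enumerate}
\item For every integer $N\geq7$ there are $r<r_N$ and a set $Z\subset\HH$ of uniform density less than $n_N$ such that the disks $B(a,r)$, $a\in Z$, cover $\HH$. In particular, some covering by disks of radius $r_N$ has uniform density less than $\vartheta_N$.
\item There is $c>0$ such that, for every sufficiently large $r$, some covering by disks of radius $r$ has uniform density at most $\sqrt{12}/\pi-c$.
\end{enumerate}
\end{thm}

The proof gives no numerical value for the gain. For packings the answer is affirmative, and the existence of a limit need not be assumed.

\begin{thm}\label{thm:pack}
For every real $N>6$ there is a constant $C_N$ such that every packing $\cC$ by disks of radius $\rho_N$ satisfies
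\[
\frac1R\int_0^R\Theta_{\cC}(o,s)\,ds\leq d_N+\frac{C_N}R,
\qquad o\in\HH,\quad R\geq1.
\]
In particular, $\liminf_{R\to\infty}\Theta_{\cC}(o,R)\leq d_N$.
\end{thm}

Thus the regular packings are densest among all packings that have a density. The average over $s$ cannot be dropped, since a single value $\Theta_{\cC}(o,R)$ with $R$ large may be close to $1$ \cite[Section~I]{BR2}.

The theorems have two consequences in function theory. We identify $\HH$ with the unit disk $\D$ and write $D^+$ for Seip's upper density, recalled in Section~\ref{sec:prelim}. Earlier bounds for $D^+$ in terms of separation can be found in~\cite{DSV}.

\begin{cor}\label{cor:seip}
If the points of $Z\subset\D$ have mutual hyperbolic distances at least $2\rho_N$, then $D^+(Z)\leq6/(N-6)$. This is sharp for every integer $N\geq7$. In particular, $Z$ is interpolating for the Bergman space $A^2$ whenever $N>18$, and this fails for $N=18$.
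\end{cor}

Minda's domain Bloch constants~\cite{Minda} measure how large a hyperbolic disk without critical points a holomorphic map $\D\to\D$ must have. For the Ahlfors--Grunsky function~\cite{AG}, which is unbounded, the largest such disk has radius $r_{12}$. For its analogue with critical points of order $m$, the radius is $r_{6m+6}$. Even bounded functions can do better.

\begin{cor}\label{cor:minda}
For every $m\geq1$ there are $r<r_{6m+6}$ and a bounded nonconstant holomorphic function $f$ on $\D$ such that all zeros of $f'$ have order at least $m$, and every hyperbolic disk of radius $r$ contains one of them.
\end{cor}

\medskip
\noindent\textbf{Sketch of the proofs.}
A geodesic through the midpoints of two sides of a tile runs along a strip of tiles. We slide the disks on one side of it through a distance $t$, an elementary earthquake in the sense of Thurston~\cite{Thurston}. The holes that open have size $O(t^2)$. In the upper half-plane, the sum of the heights of the centers changes by a periodic function of the position of the slide, and this function is not constant. Sliding along many well-placed geodesics, at every scale, gains a multiple of $t$, while a horizontal contraction closes the holes at cost $O(t^2)$. We then repeat a finite piece of the result along a self-similar tiling, which makes the density converge.

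Playing a first-order gain against the second-order change of circumradii in a sheared strip of equilateral triangles is the technique by which Zhang~\cite{Zhang} disproved the Ahlfors--Grunsky conjecture. Lemma~\ref{lem:holes} and Proposition~\ref{prop:W} are hyperbolic counterparts of two steps of his proof. The self-similar tiling is a version of B\"or\"oczky's tiling~\cite{Bo1} with incommensurable scales, as in Kakutani's splitting procedure~\cite{Kakutani} and multiscale substitution tilings~\cite{SS}.

For packings we use Fejes T\'oth's truncated Voronoi cells. We glue pieces of the potential of $T_N$ over them so that every crease is subharmonic, in the manner of Ahlfors~\cite{Ahlfors}. Jensen's formula then gives the bound.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation and records the results we quote. Section~\ref{sec:slide} treats a single slide. Many slides are combined in Section~\ref{sec:faults}, and their effect is estimated in Section~\ref{sec:weight}. Theorems~\ref{thm:cover} and~\ref{thm:pack} are proved in Sections~\ref{sec:tiling} and~\ref{sec:pack}, and the corollaries in Section~\ref{sec:cor}.

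\section{Notation and classical facts}\label{sec:prelim}

Unless stated otherwise, $\HH$ is the upper half-plane, with $z=x+iy$, area element $dA=dx\,dy/y^2$ and Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$. We put $G=\mathrm{PSL}_2(\R)$. An \emph{affine map} is an element $z\mapsto x_0+\varrho z$ of $G$. The length of an interval $J\subset\R$ is $|J|$. The letters $c,C$ denote positive constants that may depend on $N$ and may change from line to line.

The \emph{weight} of a set $E\subset\HH$ is $w(E)=\int_Ey\,dA$. Since $y$ is harmonic,
\begin{equation}\label{eq:weight}
w(B(a,r))=\area B(a,r)\cdot\Ima a.
\end{equation}
An isometry exchanging $a$ and $o$ maps $B(a,r)\cap B(o,R)$ onto $B(o,r)\cap B(a,R)$. Hence, if $\cC$ consists of the disks $B(a,r)$, $a\in Z$, then
\begin{equation}\label{eq:count}
\Theta_{\cC}(o,R)=\int_{B(o,r)}\frac{\#(Z\cap B(z,R))}{\area B(z,R)}\,dA(z).
\end{equation}
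It is therefore enough to count centers, provided the estimates are uniform.

\begin{lem}\label{lem:renewal}
Let $\lambda_1,\dots,\lambda_k\in(0,1)$ have sum $1$, with $\log\lambda_1/\log\lambda_2$ irrational, and put $H=-\sum\lambda_j\log\lambda_j$. For a finite word $\omega$ in the letters $1,\dots,k$, let $\lambda_\omega$ be the corresponding product. Then
\[
\#\{\omega:\lambda_\omega\geq h\}=\frac{1+o(1)}{Hh}\qquad(h\downarrow0).
\]
\end{lem}

\begin{proof}
The function $U(s)=e^{-s}\#\{\omega:\lambda_\omega\geq e^{-s}\}$ vanishes for $s<0$ and satisfies $U(s)=e^{-s}+\sum_j\lambda_jU(s+\log\lambda_j)$ for $s\geq0$. The step distribution of this renewal equation is nonarithmetic with mean $H$. The renewal theorem \cite[Chapter~XI, Section~1]{Feller} gives $U(s)\to H^{-1}\int_0^\infty e^{-u}\,du$.
\end{proof}

\begin{lem}[{\cite[Theorem~5.3.8]{Beardon}}]\label{lem:fixed}
Let $\Gamma\subset G$ be a lattice and let $I_1,I_2$ be nonempty open arcs of $\partial\HH$. Some hyperbolic element of $\Gamma$ has its repelling fixed point in $I_1$ and its attracting fixed point in $I_2$.
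\end{lem}

A set is \emph{separated} if the hyperbolic distances between its points are bounded away from zero. After an integration by parts, Seip's upper density of such a set reads
\[
D^+(Z)=\limsup_{R\to\infty}\ \sup_o\ \frac1R\int_1^R\frac{\#(Z\cap B(o,s))}{\sinh s}\,ds.
\]
For $\alpha>0$, let $A^{-\alpha}$ be the space of holomorphic $g$ on $\D$ with $(1-|z|^2)^\alpha|g(z)|$ bounded.

\begin{lem}[Seip~\cite{Seip}]\label{lem:seip}
A separated set $Z\subset\D$ is interpolating for $A^{-\alpha}$ if and only if $D^+(Z)<\alpha$, and for $A^2$ if and only if $D^+(Z)<1/2$.
\end{lem}

Both theorems use the same potential. Let $6<N\leq\infty$, where $T_\infty$ is the ideal triangle. Let $F$ map $T_N$ conformally onto a Euclidean equilateral triangle, vertices to vertices, and put
\[
v=\log\bigl(y|F'(z)|\bigr).
\]

\begin{lem}\label{lem:v}
The function $v$ is invariant under the symmetries of $T_N$, extends real-analytically across the open sides by even reflection, and satisfies $\Delta v=-1$. Moreover:
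\begin{enumerate}
\item If $N<\infty$ and $\mu=(N-6)/6=1/(2\pi n_N)$, then $v-\mu\log\dist(\cdot,a)$ and its gradient are bounded near each vertex $a$.
\item If $T_\infty$ has vertices $0,1,\infty$, then $v=\log y-\pi y/3+O(1)$ as $y\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The quantity $e^v$ is the norm of $dF$ from the hyperbolic to the Euclidean metric. Uniqueness of $F$ and Schwarz reflection give the symmetries, and $\Delta\log y=-1$. Translate the image of the vertex in question to $0$. In (1), use the disk model with $a=0$. Reflection in a side and a median shows that $F=z^{N/6}F_1(z^N)$, with $F_1$ holomorphic and nonzero at $0$. In (2) the same argument gives $F=e^{\pi iz/3}F_1(e^{2\pi iz})$. Differentiating proves both assertions.
\end{proof}

If $N$ is an integer or $\infty$, reflection extends $v$ to a function on $\HH$ invariant under all symmetries of the tiling. For integer $N$, in the sense of distributions,
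\begin{equation}\label{eq:lapv}
\Delta v=\frac1{n_N}\sum_{a\text{ a vertex}}\delta_a-1.
\end{equation}

\section{An axis and its slide}\label{sec:slide}

In Sections~\ref{sec:slide}--\ref{sec:weight} we fix $N\in\{7,8,\dots,\infty\}$ and write $r=r_N$, $\vartheta=\vartheta_N$, with $r_\infty=\infty$. Let $\cC_0$ be the regular covering. For $N=\infty$ it consists of the horodisks at the vertices whose boundaries pass through the centers of the adjacent tiles. We call these horodisks disks as well, and their points at infinity centers. Every point lies in at most three disks of $\cC_0$, and the interiors of the disks cover everything except the centers of the tiles. The symmetries of $\cC_0$ in $G$ form a lattice $\Gamma$. A \emph{copy} is a family $g\cC_0$ with $g\in G$; its potential is $v\circ g^{-1}$.

For $D=B(a,r)$ put $f_D=\cosh\dist(\cdot,a)/\cosh r$. For a horodisk let $\log f_D$ be the signed distance from $\partial D$, negative inside. In both cases $D=\{f_D\leq1\}$. If $D$ has highest point $x_D+ih_D$, and $h_D'=e^{-2r}h_D$, then
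\begin{equation}\label{eq:fD}
f_D(z)=\frac{(x-x_D)^2+y^2+h_Dh_D'}{(h_D+h_D')\,y}\geq\frac y{h_D+h_D'}\geq\frac y{2h_D}.
\end{equation}

An \emph{axis} is a geodesic through the midpoints of two sides of a tile. The half-turns about midpoints of sides preserve the tiling. Thus an axis joins two midpoints in each tile that it enters, and is perpendicular to a median of that tile. Composing such a half-turn with the reflection in this median gives a glide reflection along the axis that preserves the tiling. Its square is a translation, of length $\ell$ say.

Modulo this translation only finitely many disks meet the axis, and no center lies on the axis or at one of its ends. Hence there is $K\geq1$ such that
\begin{equation}\label{eq:K}
\text{a disk centered on one side of an axis reaches at most distance $K$ into the other side.}
\end{equation}

Place $\cC_0$ so that the unit semicircle $\gamma_0$ is an axis. We use the coordinates
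\[
z=\tanh\frac{\sigma+i\theta}2,\qquad
y=\frac{\sin\theta}{\cosh\sigma+\cos\theta},\qquad
\sigma\in\R,\quad0<\theta<\pi.
\]
Then $\gamma_0=\{\theta=\pi/2\}$, the half-disk under it is $\{\theta<\pi/2\}$, and $\tau_s:\sigma\mapsto\sigma+s$ is the translation along it. Let $\cC^t$ be obtained from $\cC_0$ by applying $\tau_t$ to the disks centered under $\gamma_0$.

\subsection{The holes are of second order}

\begin{lem}\label{lem:holes}
For all sufficiently small $t$, each $z\in\HH$ satisfies one of the following.
\begin{enumerate}
\item The point $z$ is interior to a disk of $\cC^t$.
\item For every unit tangent vector $\xi$ at $z$, there is $D\in\cC^t$ with
\[
\dist(z,D)\leq Ct^2,\qquad f_D(z)\leq1+Ct^2,\qquad|df_D(\xi)|\geq c.
\]
\end{enumerate}
\end{lem}

\begin{proof}
At the center of a tile, the functions $f_D$ of its three vertices equal $1$, and their gradients have equal nonzero length and make angles $2\pi/3$. This proves the lemma for $t=0$. By \eqref{eq:K}, it also proves it at points farther than $K$ from $\gamma_0$.

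The remaining region is compact modulo $\tau_\ell$, which preserves $\cC^t$. For small $t$, a point $z$ of this region that fails (1) is therefore close to the center $z_0$ of a tile $T$, which we may take from a finite list. Let $f_1,f_2,f_3$ be the functions of the three disks of $\cC^t$ corresponding to the vertices of $T$. By the implicit function theorem they take a common value $e(t)$ at a unique point $z_t$ near $z_0$, where $e$ is smooth and $e(0)=1$.

If all vertices of $T$ lie on one side of $\gamma_0$, then $e\equiv1$. Otherwise $T$ has a median perpendicular to $\gamma_0$. Reflection in this median preserves both sides of $\gamma_0$ and conjugates $\tau_t$ to $\tau_{-t}$, so $e$ is even. In either case $e(t)=1+O(t^2)$.

Near $z_0$ the three gradients are close to their unperturbed values. Thus $\max_j|df_j(\xi)|\geq c$ for each unit vector $\xi$, and
\[
1\leq\min_jf_j(z)\leq e(t)-c\dist(z,z_t).
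\]
It follows that $\dist(z,z_t)\leq Ct^2$, and so $f_j(z)\leq1+Ct^2$ for all $j$. Finally, $f_D\geq1+\tanh r\cdot\dist(\cdot,D)$ outside $D$.
\end{proof}

\subsection{Nontriviality of the first variation}

Let $\nu$ be the unit normal of $\gamma_0$ pointing out of the half-disk. Put $v_s=v\circ\tau_{-s}$ and
\[
W(s)=\int_{\gamma_0}\bigl(y\,\partial_\nu v_s-v_s\,\partial_\nu y\bigr),
\]
with respect to hyperbolic length. The derivatives of $v$ are bounded on $\gamma_0$, and $y$ decays exponentially along it. So $W$ is smooth and has period $\ell$.

\begin{prop}\label{prop:W}
The function $W$ is not constant.
\end{prop}

\begin{proof}
Near $\gamma_0$ write $v=\sum_ka_k(\theta)e^{ik\sigma}$, with $k\in(2\pi/\ell)\Z$. The equation $\Delta v=-1$ reads $v_{\sigma\sigma}+v_{\theta\theta}=-1/\sin^2\theta$, so $a_k''=k^2a_k$ for $k\neq0$. The Poisson kernel of the strip has Fourier transform
\[
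\int_\R\frac{\sin\theta}{\cosh\sigma+\cos\theta}\,e^{ik\sigma}\,d\sigma
=2\pi\,\frac{\sinh k\theta}{\sinh k\pi}.
\]
Hence, for $k\neq0$, the coefficient of $e^{-iks}$ in $W$ is
\begin{equation}\label{eq:coef}
\frac{2\pi}{\sinh k\pi}
\Bigl(a_k'(\pi/2)\sinh\frac{k\pi}2-k\,a_k(\pi/2)\cosh\frac{k\pi}2\Bigr).
\end{equation}
The glide reflection $(\sigma,\theta)\mapsto(\sigma+\ell/2,\pi-\theta)$ preserves $v$. Thus each $a_k$ is even or odd about $\pi/2$, and one of $a_k(\pi/2)$, $a_k'(\pi/2)$ vanishes.

Suppose that $W$ is constant. Then \eqref{eq:coef} shows that both vanish, so $a_k\equiv0$ for all $k\neq0$. The generator $X$ of $\tau_s$ therefore annihilates $v$ near $\gamma_0$. By symmetry, the generator $X'$ of the translations along any other axis annihilates $v$ near that axis. Take an axis crossing $\gamma_0$ at the midpoint of a side. There $X$ and $X'$ are linearly independent, so $v$ is constant on an open set. This contradicts $\Delta v=-1$.
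\end{proof}

Being periodic and nonconstant, $W$ has negative derivative somewhere. We fix a bounded open interval $I$ such that
\begin{equation}\label{eq:gain}
W(s+t)-W(s)\leq-ct\qquad\text{for $s\in I$ and all small $t\geq0$.}
\end{equation}
If a copy can be written as $S\tau_s\cC_0$ with $S$ affine and $s\in I$, we call the semicircle $S\gamma_0$ a \emph{favorable} axis of that copy. Let $Q=(0,1)\times(0,1)$.

\begin{lem}\label{lem:favorable}
For every $b\geq1$ there is $\varrho_0>0$ with the following property. Suppose that a copy has a point $z\in[0,1]\times\{1\}$ at which $f_D(z)\geq1/b$ for all its disks. Then it has a favorable axis of Euclidean radius at least $\varrho_0$, such that the closed $10K$-neighborhood of the half-disk under this axis lies in $Q$.
\end{lem}

\begin{proof}
Let $U\subset G$ consist of the elements $S\tau_s$ with $s\in I$, $S(z)=x_0+\varrho z$, and $x_0\pm e^{10K}\varrho\in(0,1)$. Since $\log|z-x_0|$ is $1$-Lipschitz on $\HH$, the last condition puts the stated neighborhood in $Q$. An element $g\in G$ has the form $S\tau_s$ exactly when $g^{-1}(\infty)=\tau_{-s}(\infty)$. For $s\in I$ these points fill an open arc $I^*$ not containing $\pm1$. Thus $U$ is open and $\varrho$ is continuous on it.

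Given $g\in G$, use Lemma~\ref{lem:fixed} to choose $\phi\in\Gamma$ with repelling point in $I^*$ and attracting point in $g^{-1}((0,1))$. For large $j$ we have $\phi^{-j}g^{-1}(\infty)\in I^*$, and $g\phi^j(\pm1)$ tend to a common point of $(0,1)$. Hence $g\phi^j\in U$. So every coset $g\Gamma$ meets $U$, and the projections of the open sets $U\cap\{\varrho>\varrho_0\}$ exhaust $G/\Gamma$ as $\varrho_0\downarrow0$.

The set where all $f_D\geq1/b$, $D\in\cC_0$, is compact modulo $\Gamma$, also for $N=\infty$. The copies in the statement therefore lie in a compact subset of $G/\Gamma$, and one $\varrho_0$ serves for all of them.
\end{proof}

\section{A family with many faults}\label{sec:faults}

Fix an initial copy with no disk centered at $\infty$, and let $t>0$ be small. A \emph{faulted family} is specified by finitely many geodesic semicircles, the \emph{faults}, and a copy $\cC_\Omega$ for each component $\Omega$ of their complement. We require the following.
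\begin{enumerate}
\item The faults have mutual distances at least $10K$, and the $10K$-neighborhoods of the half-disks under them lie in $Q$.
\item The outermost component carries the initial copy.
\item Each fault has the form $S\gamma_0$ with $S$ affine, and the copies just outside and just inside it are $S\tau_s\cC_0$ and $S\tau_{s+t}\cC_0$ for some $s\in I$.
\end{enumerate}
The family $\cC$ itself consists, for each $\Omega$, of the disks of $\cC_\Omega$ whose centers lie on the same side as $\Omega$ of every fault bounding $\Omega$.

Every fault bounding $\Omega$ is an axis of $\cC_\Omega$. By \eqref{eq:K}, the disks of $\cC_\Omega$ that we keep lie within $K$ of $\Omega$, and those we discard reach at most $K$ across the fault that cuts them off. Consequently, at points of $\Omega$ farther than $K$ from all faults, $\cC$ has the same disks as $\cC_\Omega$. Within $5K$ of a fault it has the same disks as $S\tau_s\cC^t$. In particular, Lemma~\ref{lem:holes} holds for $\cC$, and no point lies in more than six disks of $\cC$.

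From now on $c$ and $C$ are independent of $t$ and of the faults. Let $\cC^*$ be the set of disks of $\cC$ meeting $Q^*=[-1,2]\times(0,2]$. Let $l_D(y)$ be the Euclidean length of the horizontal chord of $D$ at height $y$.

\begin{lem}\label{lem:chords}
For $h,y>0$ and $b\geq1$,
\begin{equation}\label{eq:chords}
\#\{D\in\cC^*:h_D\geq h\}\leq\frac Ch,\qquad
\sum_{D\in\cC^*,\ h_D\geq by}l_D(y)\leq\frac C{\sqrt b}.
\end{equation}
\end{lem}

\begin{proof}
The Euclidean diameter of $D$ is $(1-e^{-2r})h_D$. A disk of $\cC^*$ with $h_D>1$ belongs to the initial copy and contains a Euclidean disk of fixed size meeting $Q^*$. Since the overlap is bounded, these disks lie in a fixed finite set. For $h\leq1$, the disks with $h\leq h_D\leq2h$ lie in a rectangle of Euclidean area $Ch$, and each has Euclidean area at least $ch^2$. So there are at most $C/h$ of them. Summing over dyadic ranges gives the first estimate. The second follows in the same way, since $l_D(y)\leq2\sqrt{h_Dy}$.
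\end{proof}

\begin{prop}\label{prop:faults}
There are arbitrarily small $\eps>0$ for which some faulted family has at most $2/\eps$ faults, whose Euclidean radii $\varrho_\gamma$ satisfy
\[
\sum_\gamma\varrho_\gamma\geq c\log(1/\eps).
\]
\end{prop}

\begin{proof}
Fix a large integer $\Lambda$. Starting with no faults, we add at most $\Lambda^k$ faults at stage $k=1,2,\dots$. At this stage divide $[0,1]$ into $\Lambda^k$ equal intervals $J$, and put $Q_J=J\times(0,|J|]$. We discard two kinds of intervals.

First, discard $J$ if $Q_J$ is within $10K$ of an earlier fault. A point within $10K$ of $Q_J$ is at Euclidean distance at most $C|J|$ from $J$. A point of height $y$ on a semicircle is within $\sqrt2\,y$ of one of its ends. So each of the at most $2\Lambda^{k-1}$ earlier faults removes at most $C$ intervals. We choose $\Lambda$ so large that at most a quarter of the intervals are lost.

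Second, discard $J$ if the top side of $Q_J$ is covered by disks of the current family with $h_D\geq b|J|$. By \eqref{eq:chords}, a fixed large $b$ ensures that at most another quarter are lost.

For each remaining $J$, the square $Q_J$ lies in one component $\Omega$, and there the family agrees with $\cC_\Omega$. By \eqref{eq:fD}, its top side has a point $z$ with $f_D(z)\geq1/(2b)$ for all $D\in\cC_\Omega$. Rescaling Lemma~\ref{lem:favorable}, we find a favorable axis $S\gamma_0$ of $\cC_\Omega=S\tau_s\cC_0$, of radius at least $\varrho_0|J|$, whose half-disk has its $10K$-neighborhood inside $Q_J$. Make it a fault, and assign $S\tau_{s+t}\cC_0$ to the half-disk. Conditions (1)--(3) persist.

Each stage adds at least $\varrho_0/2$ to the sum of the radii. Stop after $M$ stages and put $\eps=\Lambda^{-M}$.
\end{proof}

\section{A light covering of a rectangle}\label{sec:weight}

Let $\cC$ and $\eps$ be as in Proposition~\ref{prop:faults}, and let $0<\eta<1/10$. Let $\cD$ be the finite set of disks of $\cC$ meeting $[-3\eta,1+3\eta]\times[\eps/2,2]$. We write $O_\eta(1)$ for a quantity bounded in terms of $\eta$ and $N$, independently of $\eps$.

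\begin{lem}\label{lem:weight}
We have
\begin{equation}\label{eq:total}
\sum_{D\in\cD}w(D)\leq\vartheta\,(1+10\eta-ct)\log(1/\eps)+O_\eta(1).
\end{equation}
\end{lem}

\begin{proof}
\emph{The potential.}
For each disk define $p_D=0$ outside $D$. In $D$, for $N<\infty$ and $N=\infty$ respectively, put
\[
p_D(z)=-\int_{\dist(z,a)}^r\frac{\cosh r-\cosh s}{\sinh s}\,ds,
\qquad
p_D=1-\frac1{f_D}-\log f_D,
\]
where $a$ is the center. These functions are $C^1$ across $\partial D$. In the first case $\Delta p_D=\area(D)\delta_a-\mathbf1_D$, and in the second $\Delta p_D=-\mathbf1_D$.

Let $v_\Omega$ be the potential of $\cC_\Omega$, and set
\[
u=\vartheta v_\Omega-\sum_{D\in\cC}p_D\quad\text{on }\Omega,
\qquad
\mathfrak m=\sum_{D\in\cC}\mathbf1_D.
\]
For finite $N$ the point masses cancel, by \eqref{eq:lapv} and $\vartheta=n_N\area(D)$. Thus, for every $N$, the function $u$ is $C^1$ up to the boundary of each $\Omega$, and $\Delta u=\mathfrak m-\vartheta$ in $\Omega$.

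For finite $N$, the local description of $\cC$ shows that $|u|\leq C$. For $N=\infty$ the same holds except deep inside the horodisks. In the coordinates of Lemma~\ref{lem:v}(2), the horodisk at $\infty$ has $1/f_D=2y/\sqrt3=\vartheta\pi y/3$. The linear terms therefore cancel, and $u=(1-\vartheta)\log f_D+O(1)$ there. By \eqref{eq:fD}, in all cases
\[
|u(z)|\leq C+C\sum_{D\ni z}\log(2h_D/y).
\]
Summing \eqref{eq:chords} over $b=1,2,4,\dots$ now gives
\begin{equation}\label{eq:uint}
\int_{-1}^2|u(x+iy)|\,dx\leq C,\qquad0<y\leq2.
\end{equation}

\medskip
\noindent\emph{Green's formula.}
Choose smooth cutoffs $0\leq\chi_1,\chi_2\leq1$. Let $\chi_1=1$ on $[-4\eta,1+4\eta]$, with support in $[-5\eta,1+5\eta]$. Let $\chi_2=1$ on $[\eps,1]$, with support in $[\eps/2,2]$ and $|\chi_2^{(j)}(y)|\leq Cy^{-j}$ for $j=1,2$. Put $\varphi=y\chi_1(x)\chi_2(y)$.

Apply Green's formula in each $\Omega$ and add. The boundary terms of the $p_D$ cancel, leaving
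\begin{equation}\label{eq:green}
\int(\mathfrak m-\vartheta)\varphi\,dA
=\int u\,\Delta\varphi\,dA
+\vartheta\sum_\gamma\int_\gamma\bigl(\varphi\,\partial_\nu[v]-[v]\,\partial_\nu\varphi\bigr).
\end{equation}
Here $[v]$ is the inner potential minus the outer one, and $\nu$ points out of the half-disk under $\gamma$.

We have $\Delta\varphi\,dA=(\varphi_{xx}+\varphi_{yy})\,dx\,dy$ and $\varphi_{xx}=O_\eta(1)$. Also $|\varphi_{yy}|\leq C/y$, and $\varphi_{yy}$ vanishes unless $y\in[\eps/2,\eps]\cup[1,2]$. By \eqref{eq:uint}, the first term on the right of \eqref{eq:green} is $O_\eta(1)$.

On a fault, $[v]$ and $\partial_\nu[v]$ are bounded. The function $\varphi-y$ vanishes there above height $\eps$. Below that height it is $O(y)$, together with its hyperbolic gradient. The part of a semicircle below height $\eps$ has Euclidean length at most $\pi\eps$. Replacing $\varphi$ by $y$ therefore costs $O(\eps)$ for each fault, and $O(1)$ in total. After the replacement, the integral over $\gamma=S\gamma_0$ equals
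\[
\varrho_\gamma\bigl(W(s+t)-W(s)\bigr),
\]
because $y\circ S=\varrho_\gamma y$. Since $\int\varphi\,dA\leq(1+10\eta)\log(4/\eps)$, it follows from \eqref{eq:gain} and Proposition~\ref{prop:faults} that $\int\mathfrak m\varphi\,dA$ is bounded by the right side of \eqref{eq:total}.

\medskip
\noindent\emph{Removing the cutoffs.}
The first estimate in \eqref{eq:chords} bounds both the number and the heights of the disks of $\cD$ with $h_D>\eta$. As $w(D)\leq\pi h_D$, their total weight is $O_\eta(1)$. On the other disks of $\cD$ we have $\varphi=y$ above height $\eps$. Every disk of $\cD$ has $h_D\geq\eps/2$, so by \eqref{eq:chords} the total weight below height $\eps$ is
\[
\int_0^\eps\sum_{D\in\cD}l_D(y)\,\frac{dy}y
\leq C\int_0^\eps\sqrt{\frac y\eps}\,\frac{dy}y\leq C.
\]
Hence $\sum_{\cD}w(D)\leq\int\mathfrak m\varphi\,dA+O_\eta(1)$.
\end{proof}

We now close the holes without changing the weight.

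\begin{prop}\label{prop:rectangle}
There are $0<\eps<1/10$ and finitely many disks of radius $r_N$, none centered at $\infty$, whose interiors cover $[0,1]\times[\eps,1]$ and whose total weight is less than $\vartheta_N\log\frac1{3\eps}$.
\end{prop}

\begin{proof}
Put $\eta=C_1t^2$, where $C_1$ is a large constant. For $D\in\cD$, let $D'$ be the horizontal translate of $D$ with $x_{D'}=(1-\eta)x_D$. It has the same radius and weight as $D$. For $z'=(1-\eta)x+iy$, formula \eqref{eq:fD} gives
\begin{equation}\label{eq:contract}
f_{D'}(z')\leq f_D(z)-\eta\,\frac{(x-x_D)^2}{(h_D+h_D')y}
\leq f_D(z)-\eta\,\frac{\bigl(y\,\partial_xf_D(z)\bigr)^2}{4f_D(z)}.
\end{equation}

Every point of $[0,1]\times[\eps,1]$ equals $z'$ for some $z\in[0,1+2\eta]\times[\eps,1]$. If $z$ is interior to a disk $D\in\cC$, then $D\in\cD$ and $z'$ is interior to $D'$. Otherwise take the disk $D$ given by Lemma~\ref{lem:holes}(2) for the unit vector $y\,\partial_x$. If $C_1$ is large and $t$ is small, then $\dist(z,D)\leq\eta/2$, so $D\in\cD$. Moreover, \eqref{eq:contract} gives
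\[
f_{D'}(z')\leq1+Ct^2-c\eta<1.
\]
Thus the interiors of the disks $D'$ cover the rectangle.

The constant $C_1$ does not depend on $t$. Fix $t>0$ so small that $10C_1t^2<ct$ in \eqref{eq:total}, and then take $\eps$ sufficiently small.
\end{proof}

\section{Proof of the covering theorem}\label{sec:tiling}

The next result turns a covering of one rectangle into a covering of $\HH$ with a uniform density.

\begin{prop}\label{prop:tiling}
Let $0<\eps<1/10$ and $0<r<\infty$. Let $P\subset\HH$ be a finite set such that the disks $B(p,r)$, $p\in P$, cover $[0,1]\times[\eps,1]$. There are $H\geq\log\frac1{3\eps}$ and a countable set $\mathcal S$ of affine maps, both depending only on $\eps$, such that the disks of radius $r$ about the points of
\[
Z=\{S(p):S\in\mathcal S,\ p\in P\}
\]
cover $\HH$. Counted with multiplicity, $Z$ has uniform density $n=H^{-1}\sum_{p\in P}\Ima p$.
\end{prop}

\begin{proof}
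In this proof the constants may depend on $\eps$ and $P$.

\medskip
\noindent\emph{The tiling.}
Divide $[0,1]$ into consecutive intervals $J_1,\dots,J_k$ of lengths $\lambda_j\in[\eps,3\eps]$, with $\log\lambda_1/\log\lambda_2$ irrational. Then $k\geq3$, and $H=-\sum\lambda_j\log\lambda_j\geq\log\frac1{3\eps}$. Let $S_j$ be the affine map taking $[0,1]$ onto $J_j$, and let $S_\omega$ be the composition along a word $\omega$. Put
\[
E=\bigcup_jJ_j\times[\lambda_j,1]\subset[0,1]\times[\eps,1].
\]
The sets $S_\omega E$ tile $[0,1]\times(0,1]$. Since $S_2$ has its fixed point in $(0,1)$, the images of $E$ under
\[
\mathcal S=\bigcup_{j\geq0}\{S_2^{-j}S_\omega:\omega\text{ a finite word}\}
\]
tile $\HH$. This proves the covering assertion.

The tiles are congruent, and each point $S(p)$ lies at bounded distance from $SE$. So every unit disk contains at most $C$ points of $Z$. Consequently, for every set $V$,
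\begin{equation}\label{eq:crude}
\#(Z\cap V)\leq C\area\{z:\dist(z,V)\leq1\}.
\end{equation}

\medskip
\noindent\emph{Counting in rectangles.}
We claim that, uniformly over all intervals $J\subset\R$,
\begin{equation}\label{eq:box}
\#\bigl(Z\cap(J\times[h,|J|])\bigr)=(n+o(1))\frac{|J|}h
\qquad\text{as }|J|/h\to\infty.
\end{equation}
Write $J_S=S([0,1])$ and $h_1=\sqrt{h|J|}$. The maximal intervals $J_S$ of length at most $h_1$ tile $\R$, and their lengths are at least $\eps h_1$. For each of them, the points $SS_\omega(p)$ lie within Euclidean distance $Ch_1$ of $J_S$ and have heights $|J_S|\lambda_\omega\Ima p$. By Lemma~\ref{lem:renewal}, the number of these points of height at least $h$ is $(n+o(1))|J_S|/h$. Summing over $S$, they contribute $(n+o(1))(|J|+O(h_1))/h$ to \eqref{eq:box}. All other points of $Z$ have height at least $ch_1$, so by \eqref{eq:crude} they contribute $O(|J|/h_1)$. This proves the claim.

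\medskip
\noindent\emph{Counting in disks.}
Both \eqref{eq:crude} and \eqref{eq:box} are unchanged when an affine map is applied to $Z$. Affine maps act transitively on $\HH$. It therefore suffices to treat $o=i$ using only these two estimates. We have
\[
B(i,R)=\{x^2+y^2+1\leq2y\cosh R\},\qquad\area B(i,R)\sim\pi e^R.
\]
Fix a large $X$. Over $[-X,X]$, the lower boundary of this disk is $y=(1+o(1))(1+x^2)e^{-R}$. By \eqref{eq:crude}, the part of the disk over $[-X,X]$ and above any fixed height contains $O(R)$ points of $Z$. Apply \eqref{eq:box} to the intervals of a partition of $[-X,X]$, and let the mesh tend to zero after $R\to\infty$. This gives
\[
\#\bigl(Z\cap B(i,R)\cap\{|x|\leq X\}\bigr)
=(n+o(1))\,e^R\int_{-X}^X\frac{dx}{1+x^2}.
\]
The $1$-neighborhood of the rest of the disk lies in $B(i,R+1)\cap\{|z|\geq X/e\}$. The half-plane $\{|z|\geq X/e\}$ subtends an angle $O(1/X)$ at $i$, so the rest contains at most $Ce^R/X$ points. Letting $X\to\infty$ completes the proof.
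\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
\emph{For (1).}
Let $P$ be the set of centers in Proposition~\ref{prop:rectangle}. By \eqref{eq:weight},
\[
\sum_{p\in P}\Ima p<n_N\log\frac1{3\eps}.
\]
The open disks cover a compact rectangle, so they still do after we decrease the radius to some $r<r_N$ and move the centers slightly. Since $\mathcal S$ is countable and affine maps act freely, a generic small displacement makes all the points $S(p)$ distinct. Proposition~\ref{prop:tiling} gives the required set $Z$. The last assertion follows from \eqref{eq:count}.

\emph{For (2).}
Apply Proposition~\ref{prop:rectangle} with $N=\infty$. The total weight is $(\vartheta_\infty-c)\log\frac1{3\eps}$ for some $c>0$. Replace each horodisk by the disk of radius $r$ with the same highest point. These disks increase with $r$, and their interiors exhaust the open horodisk. So they have smaller weight, and they cover the rectangle for all large $r$. Now apply Proposition~\ref{prop:tiling} as in (1), together with \eqref{eq:weight} and \eqref{eq:count}.
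\end{proof}

\section{The packing bound}\label{sec:pack}

Let $N>6$ be real, and write $\rho=\rho_N$, $r=r_N$. Let $a_*,b_*$ be two vertices of $T_N$, let $e_*$ be the midpoint of $a_*b_*$, and let $c_*$ be the center. By symmetry, the normal derivative of $v$ vanishes on the sides and medians of $T_N$, and $\nabla v(c_*)=0$.

\subsection{Monotonicity of the potential}

Let $X$ generate the rotations about $a_*$, directed from $a_*c_*$ toward $a_*b_*$. Let $Y$ generate the rotations about $c_*$, directed from $c_*e_*$ toward $c_*b_*$.

\begin{lem}\label{lem:mono}
We have $Xv\leq0$ on the triangle $a_*b_*c_*$, and $Yv\leq0$ on the triangle $b_*e_*c_*$.
\end{lem}

\begin{proof}
\emph{Sides and medians.}
We first show that $v$ is nondecreasing from $a_*$ to $e_*$ and from $a_*$ to $c_*$. This is a gradient estimate of the kind known for Neumann eigenfunctions of right triangles; compare~\cite{AtB}. After a Euclidean similarity, $F$ takes $a_*,e_*,c_*$ to $0,\sqrt3,\sqrt3+i$. In the coordinate $\zeta=\xi_1+i\xi_2=F(z)$, the hyperbolic metric is $e^U|d\zeta|$ with $U=-v\circ F^{-1}$. Hence $\Delta_0U=e^{2U}$, where $\Delta_0$ is the Euclidean Laplacian. The functions
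\[
P_1=\partial_1U,\qquad P_2=\sqrt3\,\partial_2U
\]
satisfy $\Delta_0P_j=2e^{2U}P_j$. It suffices to prove that both are nonpositive on the triangle with vertices $0,\sqrt3,\sqrt3+i$.

Invert the expansion in the proof of Lemma~\ref{lem:v}. With $\kappa=6/N<1$, it gives $F^{-1}(\zeta)=\zeta^\kappa F_2(\zeta^6)$, where $F_2$ is holomorphic and $k=|F_2(0)|>0$. Thus $U$ differs from
\[
\log\frac{2\kappa k|\zeta|^{\kappa-1}}{1-k^2|\zeta|^{2\kappa}}
\]
by a function with gradient $O(|\zeta|^5)$. The displayed function decreases with $|\zeta|$ near $0$, so $\limsup P_j\leq0$ at $0$. At the other two corners $\nabla U=0$.

A positive supremum of $\max(P_1,P_2)$ would therefore be attained away from the corners. The equation excludes an interior point. On each leg one $P_j$ vanishes and the other extends evenly, which excludes the legs. On the hypotenuse $\nabla U$ is tangential, so $P_1=P_2$. Both functions would attain their maximum there, and by Hopf's lemma both would have positive outward normal derivative. But $3P_1+P_2$ is a multiple of the derivative of $U$ in the direction of the hypotenuse. It is even across the hypotenuse, so its normal derivative is zero. This contradiction proves the claim.

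\medskip
\noindent\emph{Rotations.}
Isometries commute with $\Delta$, so $Xv$ and $Yv$ are harmonic. The field $X$ is normal to $a_*b_*$ and $a_*c_*$, so $Xv=0$ there. On $c_*b_*$, the gradient of $v$ is tangential and points toward $c_*$, while the tangential component of $X$ points toward $b_*$. Thus $Xv\leq0$ on that side. Similarly, $Yv=0$ on $c_*e_*$ and $c_*b_*$, and $Yv\leq0$ on $e_*b_*$.

It remains to examine the poles. Near $a_*$, the function $Xv$ is bounded by Lemma~\ref{lem:v}(1). In the disk model with $b_*=0$, the same lemma gives
\[
Xv=\mu\,\frac{\langle X(0),z\rangle}{|z|^2}+O(1),
\]
and likewise for $Y$. Each of $X(0),Y(0)$ is an outward normal to a side of the triangle concerned, so the leading term is nonpositive. Both functions are thus bounded above. The maximum principle, with finitely many exceptional boundary points, completes the proof.
\end{proof}

\subsection{A potential for an arbitrary packing}

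\begin{prop}\label{prop:psi}
Let the points of $Z\subset\HH$ have mutual distances at least $2\rho$. There is a function $\psi$ on $\HH$ such that
\begin{equation}\label{eq:psi}
\Delta\psi\geq\frac1{n_N}\sum_{a\in Z}\delta_a-1,\qquad
\bigl|\psi-\mu\log\min\{1,\dist(\cdot,Z)\}\bigr|\leq C.
\end{equation}
\end{prop}

\begin{proof}
\emph{The cells.}
No point is at distance less than $r$ from three points of $Z$. Indeed, two of them would subtend an angle at most $2\pi/3$ at that point. By the law of cosines, the hyperbolic cosine of their distance would be less than $\cosh^2r+\frac12\sinh^2r=\cosh2\rho$.

For $a\in Z$, let $V_a$ be the intersection of its Voronoi cell with $B(a,r)$. Each other point $b\in Z$ with $\dist(a,b)<2r$ cuts a cap from $B(a,r)$ along the common chord of $B(a,r)$ and $B(b,r)$. By the preceding paragraph, these caps have disjoint interiors. Hence $V_a$ is a union of circular sectors and right triangles $aec'$. Here $e$ is the midpoint of $ab$, and $c'$ is an end of the common chord. The angles $\alpha$ at $a$ and $\beta$ at $c'$ satisfy
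\[
\cos\alpha=\frac{\tanh\dist(a,e)}{\tanh r},\qquad
\sin\beta=\frac{\sinh\dist(a,e)}{\sinh r}.
\]
Since $\dist(a,e)\geq\rho$, we have $\alpha\leq\pi/N$ and $\pi/3\leq\beta<\pi/2$.

Let $\iota$ be the isometry taking $a$ to $a_*$, $c'$ to $c_*$, and $e$ to the side of $a_*c_*$ containing $b_*$. The angle bounds show that $\iota$ maps the triangle $aec'$ into $a_*b_*c_*$, and its side $ec'$ into $b_*e_*c_*$.

\medskip
\noindent\emph{The function.}
Let $v_*(s)$ be the value of $v$ at the point of $a_*c_*$ at distance $s$ from $a_*$. Define
\[
\psi=
\begin{cases}
v\circ\iota&\text{on each right triangle }aec',\\
v_*(\dist(\cdot,a))&\text{on each sector of }V_a,\\
v(c_*)&\text{outside }\bigcup_aV_a.
\end{cases}
\]
The bound in \eqref{eq:psi} follows from Lemma~\ref{lem:v}(1).

In the right triangles $\Delta\psi=-1$, and outside the cells $\Delta\psi=0$. For the sectors, use polar coordinates $(s,\theta)$ about $a_*$, with $\theta=0$ on $a_*c_*$. The function $v$ is even in $\theta$, so Lemma~\ref{lem:mono} gives $v_{\theta\theta}(s,0)\leq0$. Therefore
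\[
\Delta\psi=v_*''+\coth s\cdot v_*'=-1-\frac{v_{\theta\theta}(s,0)}{\sinh^2s}\geq-1.
\]

\medskip
\noindent\emph{The interfaces.}
Along a radius $ac'$, both adjacent pieces have the values $v_*$ and zero normal derivative. Along the arc of a sector, $v_*(r)=v(c_*)$ and $v_*'(r)=0$. So $\psi$ is $C^1$ across these curves.

Across a side $ae$ or $ec'$, the adjacent piece is the mirror image of $aec'$, lying in $V_a$ or $V_b$ respectively. Thus $\psi$ is continuous there. Under $\iota$, the outward normals of $aec'$ on these two sides become positive multiples of $X$ and $Y$ respectively. By Lemma~\ref{lem:mono}, the outward normal derivatives from both adjacent pieces are nonpositive. The singular part of $\Delta\psi$ on such a side is minus their sum, and is therefore nonnegative.

At corners other than the points of $Z$, the function $\psi$ is Lipschitz and no mass arises. At each $a\in Z$ the logarithmic pole contributes the mass $2\pi\mu=1/n_N$. This proves \eqref{eq:psi}.
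\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Let $Z$ be the set of centers, and let $M(s)$ be the mean of $\psi$ on $\partial B(o,s)$. Since $Z$ is separated, \eqref{eq:psi} gives $|M(s)|\leq C$ for $s\geq1$. By Jensen's formula,
\[
M(R)-M(1)\geq\int_1^R
\frac{n_N^{-1}\#(Z\cap B(o,s))-\area B(o,s)}{2\pi\sinh s}\,ds.
\]
As $\area B(o,s)=2\pi\sinh s\,\tanh(s/2)$, we obtain
\begin{equation}\label{eq:jensen}
\int_1^R\frac{\#(Z\cap B(o,s))}{2\pi\sinh s}\,ds\leq n_NR+C,
\qquad o\in\HH,\quad R\geq1.
\end{equation}
The integrand is bounded, and $\tanh(s/2)=1+O(e^{-s})$. Hence the denominator may be replaced by $\area B(o,s)$ at the cost of another constant. Now apply \eqref{eq:count}, and use $\Theta_{\cC}\leq1$ for $0<s<1$.
\end{proof}

\section{The function-theoretic consequences}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:seip}]
Inequality \eqref{eq:jensen} gives $D^+(Z)\leq2\pi n_N=6/(N-6)$. For the vertices of the regular tiling we may use $v$ in place of $\psi$. By \eqref{eq:lapv}, Jensen's formula is then an equality, and $D^+(Z)=6/(N-6)$. This number equals $1/2$ at $N=18$, so the last assertion follows from Lemma~\ref{lem:seip}.
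\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minda}]
Take $Z$ and $r$ from Theorem~\ref{thm:cover}(1) with $N=6m+6$. Let $Z'$ be a maximal subset of $Z$ with mutual distances at least $(r_N-r)/2$. Every point is within $(r+r_N)/2<r_N$ of $Z'$, and
\[
D^+(Z')<2\pi n_N=\frac1m.
\]
Choose $\alpha$ with $D^+(Z')<\alpha<1/m$, and a point $z_0\in Z'$. By Lemma~\ref{lem:seip}, some $g\in A^{-\alpha}$ equals $1$ at $z_0$ and vanishes on the rest of $Z'$. Let $f$ be a primitive of $\bigl((z-z_0)g(z)\bigr)^m$. Then $f$ is nonconstant, $f'$ vanishes on $Z'$, and all zeros of $f'$ have order at least $m$. Finally, $|f'(z)|\leq C(1-|z|)^{-m\alpha}$ with $m\alpha<1$, so $f$ is bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahlfors}
L.~V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem{AG}
L.~V. Ahlfors and H.~Grunsky, \emph{\"Uber die Blochsche Konstante}, Math. Z. \textbf{42} (1937), 671--673.

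\bibitem{AtB}
R.~Atar and K.~Burdzy, \emph{On Neumann eigenfunctions in lip domains}, J. Amer. Math. Soc. \textbf{17} (2004), 243--265.

\bibitem{Beardon}
A.~F. Beardon, \emph{The Geometry of Discrete Groups}, Springer, 1983.

\bibitem{Bo1}
K.~B\"or\"oczky, \emph{Sphere packings in spaces of constant curvature I} (Hungarian), Mat. Lapok \textbf{25} (1974), 265--306.

\bibitem{Bo2}
K.~B\"or\"oczky, \emph{Packing of spheres in spaces of constant curvature}, Acta Math. Acad. Sci. Hungar. \textbf{32} (1978), 243--261.

\bibitem{BR1}
L.~Bowen and C.~Radin, \emph{Densest packing of equal spheres in hyperbolic space}, Discrete Comput. Geom. \textbf{29} (2003), 23--39.

\bibitem{BR2}
L.~Bowen and C.~Radin, \emph{Optimally dense packings of hyperbolic space}, Geom. Dedicata \textbf{104} (2004), 37--59; arXiv:math/0211417.

\bibitem{DSV}
P.~Duren, A.~Schuster and D.~Vukoti\'c, \emph{On uniformly discrete sequences in the disk}, in Quadrature Domains and Their Applications, Birkh\"auser, 2005, 131--150.

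\bibitem{FK}
G.~Fejes T\'oth and W.~Kuperberg, \emph{Packing and covering with convex sets}, in Handbook of Convex Geometry, North-Holland, 1993, 799--860.

\bibitem{FT1}
L.~Fejes T\'oth, \emph{Kreisausf\"ullungen der hyperbolischen Ebene}, Acta Math. Acad. Sci. Hungar. \textbf{4} (1953), 103--110.

\bibitem{FT2}
L.~Fejes T\'oth, \emph{Kreis\"uberdeckungen der hyperbolischen Ebene}, Acta Math. Acad. Sci. Hungar. \textbf{4} (1953), 111--114.

\bibitem{FT3}
L.~Fejes T\'oth, \emph{Regular Figures}, Pergamon, 1964.

\bibitem{Feller}
W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed., Wiley, 1971.

\bibitem{Kakutani}
S.~Kakutani, \emph{A problem of equidistribution on the unit interval $[0,1]$}, Lecture Notes in Math. \textbf{541}, Springer, 1976, 369--375.

\bibitem{Kershner}
R.~Kershner, \emph{The number of circles covering a set}, Amer. J. Math. \textbf{61} (1939), 665--671.

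\bibitem{Minda}
C.~D. Minda, \emph{Domain Bloch constants}, Trans. Amer. Math. Soc. \textbf{276} (1983), 645--655.

\bibitem{Seip}
K.~Seip, \emph{Beurling type density theorems in the unit disk}, Invent. Math. \textbf{113} (1993), 21--39.

\bibitem{SS}
Y.~Smilansky and Y.~Solomon, \emph{Multiscale substitution tilings}, Proc. Lond. Math. Soc. \textbf{123} (2021), 517--564.

\bibitem{Thurston}
W.~P. Thurston, \emph{Earthquakes in two-dimensional hyperbolic geometry}, in Low-Dimensional Topology and Kleinian Groups, Cambridge Univ. Press, 1986, 91--112.

\bibitem{Zhang}
T.~Zhang, \emph{The Bloch constant is strictly smaller than the Ahlfors--Grunsky value}, arXiv:2610.16808 (2026).

\end{thebibliography}
\end{document}
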